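\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}\newcommand{\la}{\lambda}\newcommand{\ep}{\epsilon}
\newcommand{\aA}{\mathcal A}\newcommand{\HH}{\mathcal H}\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}\newcommand{\ZZ}{\mathcal Z}\newcommand{\II}{\mathcal I}
\newcommand{\ee}{\mathbf e}\newcommand{\dd}{\,\mathrm d}
\newcommand{\rs}{\rightsquigarrow}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Global exact controllability of the bilinear wave equation
on a torus of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the wave equation on $\T^d$ with finitely many scalar bilinear
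controls. Its exact controllability was known in dimension one, near an
equilibrium. We prove it globally and for every $d$. The control acts through
$2d+1$ Fourier modes and two potentials taken from a dense subset of $C^r$.
Any two non-zero, sufficiently regular states can be joined in any time
exceeding the sum of the radii of the largest balls on which they vanish. This
time is optimal if one of the states has full support. The proof adapts a
scheme of Duca and Nersesyan. We build a trajectory along which the two
potentials control the linearised equation up to a compact error, so that its
reachable set is closed. A saturation property of the Fourier modes makes this
set dense. The inverse mapping theorem and an approximate controllability
result in a strong norm complete the argument.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

This paper is concerned with the controllability of the wave equation
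\begin{equation}\label{0.1}
\p_t^2w-\Delta w+\kappa w=\langle u(t),Q(x)\rangle w,\qquad
x\in\T^d=\R^d/2\pi\Z^d,
\end{equation}
where $\kappa$ is a real number, $Q:\T^d\to\R^q$ is a continuous field, and
$w$ is real-valued. The control is the function $u:[0,T]\to\R^q$, and the
state is the pair $W=(w,\p_tw)$. For a continuous control and an initial
condition
\begin{equation}\label{0.2}
W(0)=W_0
\end{equation}
in $H^1\times L^2$, there is a unique solution $W\in C([0,T];H^1\times L^2)$.

The zero state can be neither left nor reached. For $W\ne0$, let
$$
R(W)=\max_{x\in\T^d}\operatorname{dist}(x,\operatorname{supp}W)
$$
be the radius of the largest ball on which $W$ vanishes. Waves travel at unit
speed, so $W_0$ can be steered to $W_1$ in time $T$ only if
\begin{equation}\label{0.3}
T\ge|R(W_0)-R(W_1)|.
\end{equation}
Our result reads as follows.

\begin{mt}
For any integers $d\ge1$ and $r\ge0$, there are a number $\sigma$ and a dense
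subset $\MM$ of $C^r(\T^d;\R)^2$ with the following property. Let
$\kappa\in\R$ and $(\mu_1,\mu_2)\in\MM$, and suppose that the span of the
components of $Q$ contains
\begin{equation}\label{0.4}
\mathbf1,\ \cos x_1,\ \sin x_1,\ \dots,\ \cos x_d,\ \sin x_d,\ \mu_1,\ \mu_2.
\end{equation}
Then, for any non-zero $W_0,W_1\in H^\sigma\times H^{\sigma-1}$ and any
$$
T>R(W_0)+R(W_1),
$$
there is a control $u\in C^r([0,T];\R^q)$ such that the solution of
\eqref{0.1}, \eqref{0.2} satisfies $W(T)=W_1$.
\end{mt}

Thus every $T>2\pi\sqrt d$ is suitable for all pairs of states, and every
$T>0$ is suitable for states with full support. By \eqref{0.3}, the bound on
$T$ is optimal whenever one of the two states has full support. A version in
larger spaces is given in Theorem~\ref{T:2.2}.

The study of such systems goes back to Ball, Marsden, and
Slemrod~\cite{BMS}. They showed that the set reachable with controls in $L^p$,
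$p>1$, has empty interior in any infinite-dimensional phase space on which the
control operators are bounded. Hence the Main Theorem cannot hold for a field
of class $C^\infty$. Beauchard~\cite{B} proved that the equation on the unit
interval, with Neumann conditions and one generic potential, is locally exactly
controllable near a constant state for $T>2$, and that this fails for small
controls when $T<2$. Beauchard and Laurent~\cite{BL} treated nonlinear
equations, and Cannarsa, Martinez, and Urbani~\cite{CMU} a degenerate one.
These results are local and one-dimensional, and they rest on a trigonometric
moment problem. For $d\ge2$, the eigenvalues of the Laplacian on $\T^d$ have
unbounded multiplicities. The linearisation at a constant state is then not
even approximately controllable, whatever the field $Q$.

In higher dimensions, the known results concern approximate controllability.
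Pozzoli~\cite{P} obtained it in small time for a class of initial states, by
adapting the saturation method of~\cite{AS,DN1}. Beauchard, Perrin, and
Pozzoli~\cite{BPP} studied global approximate controllability in the energy
space and its minimal time. To our knowledge, the Main Theorem is the first
exact controllability result for \eqref{0.1} with $d\ge2$, and the first global
one for any $d$. For Schr\"odinger equations on the circle, global exact
controllability in small time was recently proved by Nersesyan~\cite{N}.

We follow the strategy used by Duca and Nersesyan~\cite{DN} for the
one-dimensional nonlinear Schr\"odinger equation. Their linearised control
operator has closed image, being the sum of a surjective operator and a compact
one. It has dense image by saturation, so it is onto. In~\cite{DN}, the
surjective part comes from a moment problem. Here that tool is unavailable, and
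the main task is to replace it. As in Coron's return method~\cite{C}, we
linearise along a non-stationary trajectory.

The mechanism can be described formally as follows. To each large $n\in\Z^d$ we
attach a much larger integer $m_n$, and we include in $\mu_1$ or $\mu_2$ a term
$\cos(m_nx_1)g_n(x)$, where $g_n$ has frequency $n$. A control oscillating at a
frequency slightly below $m_n$ creates no resonant wave. At second order,
however, it acts as a potential proportional to $g_n^2$. Different modes $n$
are thus addressed by different time frequencies, even when they have the same
eigenvalue. The same principle underlies two-photon Raman transitions in atomic
physics. The difficulty is that unwanted waves of frequency comparable to $m_n$
would be very large in the norm of the phase space. We exclude them to
sufficiently high order by an arithmetic choice of the frequencies and by
alternating between $\mu_1$ and $\mu_2$. The scales are treated on successive
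shrinking time intervals, as in the Lebeau--Robbiano method~\cite{LR}.

The set $\MM$ is constructed explicitly, and we do not claim that it is
residual. The exponent $\sigma$ is large and has not been optimised. We do not
determine the minimal time when both $R(W_0)$ and $R(W_1)$ are positive.

\subsubsection*{Notation}

We write $e_k(x)=e^{ik\cdot x}$, $\la_k=(1+|k|^2)^{1/2}$, and
$\Lambda=(1-\Delta)^{1/2}$.

\smallskip\noindent
$\aA^\sigma$ is the space of $f=\sum\hat f(k)e_k$ with
$|f|_\sigma=\sum\la_k^\sigma|\hat f(k)|<\infty$. For $\sigma\ge0$ it is an
algebra, and its nowhere vanishing elements are invertible (Wiener's lemma).

\smallskip\noindent
$X^\sigma=\aA^\sigma\times\aA^{\sigma-1}$. We use the basis and the norm
$$
\ee_{k,\ep}=(e_k,-i\ep\la_ke_k),\quad k\in\Z^d,\ \ep=\pm1,\qquad
\Big\|\sum c_{k,\ep}\ee_{k,\ep}\Big\|_\sigma=\sum\la_k^\sigma|c_{k,\ep}|.
$$
$X^\sigma_\R$ is the subspace of real pairs, and $\Pi_N$ is the projection to
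the modes $|k|\le N$. A real state is \emph{positive} if its first component is
positive everywhere. An example is $W_*=(\mathbf1,0)$.

\smallskip\noindent
$\HH$ is the real span of the first $2d+1$ functions in \eqref{0.4}. A
\emph{low-mode control} of duration $t$ is an element of
$C_c^\infty((0,t);\HH)$.

\smallskip\noindent
$\chi\in C_c^\infty((0,1);\R)$ is a fixed function with $\int\chi^2=1$.

\section{Controllability of the linearised equation}\label{S:1}

Adding a constant to the control, we may take $\kappa=1$. Let
$$
A=\begin{pmatrix}0&1\\-\Lambda^2&0\end{pmatrix},\qquad
B_\varphi=\begin{pmatrix}0&0\\\varphi&0\end{pmatrix},\qquad
Z_\varphi=\begin{pmatrix}\varphi&0\\0&-\varphi\end{pmatrix}.
$$
Then \eqref{0.1} becomes $\dot W=AW+B_{V(t)}W$ with $V=\langle u,Q\rangle$. As
$A\ee_{k,\ep}=-i\ep\la_k\ee_{k,\ep}$, the group $e^{tA}$ is isometric on each
$X^\sigma$. For $\sigma\ge1$, the operator $B_\varphi:X^{\sigma-1}\to X^\sigma$
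has norm at most $C|\varphi|_{\sigma-1}$. Moreover,
\begin{equation}\label{1.1}
B_\varphi B_\psi=0,\qquad[A,B_\varphi]=Z_\varphi,\qquad
[Z_\psi,B_\varphi]=-2B_{\varphi\psi}.
\end{equation}
We record some standard facts on bounded perturbations of a group.

\begin{proposition}\label{P:1.1}
Let $\sigma\ge1$ and $V\in C([0,T];\aA^{\sigma-1})$. The propagator $U_V(t)$ is
an automorphism of $X^\sigma$ depending analytically on $V$. The derivative of
$U_V=U_V(T)$ in a direction $V'$ is
\begin{equation}\label{1.2}
U_V\int_0^TU_V(t)^{-1}B_{V'(t)}U_V(t)\dd t.
\end{equation}
The following limits hold strongly in $X^\sigma$.
\begin{itemize}
\item[(a)] For smooth $\varphi$, the propagator of $h^{-1}\chi^2(t/h)\varphi$
over $[0,h]$ and its inverse tend to $e^{B_\varphi}$ and $e^{-B_\varphi}$ as
$h\to0^+$.
\item[(b)] If $K_h\to K$ in operator norm as $h\to0^+$, then
$e^{hA+K_h}\to e^K$.
\item[(c)] The time-ordered product of the operators $e^{hA}e^{hB_{V(lh)}}$,
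$0\le l<n$, where $h=T/n$, tends to $U_V$ as $n\to\infty$.
\end{itemize}
\end{proposition}

From now on, we fix the integers
\begin{equation}\label{1.3}
\rho=7r+2,\qquad\gamma=2\rho+16,\qquad b=30\gamma(d+1),\qquad
s=4\gamma(d+1)b,
\end{equation}
and we take $X^s_\R$ as the phase space.

\subsection{Approximate controllability}

The space $\HH$ is saturating in the following sense: if $\HH_0=\HH$ and
$\HH_j$ is spanned by the products $\varphi\psi$ with $\varphi\in\HH$ and
$\psi\in\HH_{j-1}$, then $\bigcup_j\HH_j$ is the space of all real
trigonometric polynomials. We use this as in~\cite{DN}, except that the
reference control is chosen by an extremal argument in the style of
Krener~\cite{K}.

\begin{proposition}\label{P:1.2}
Let $Y\in X^s_\R$ be positive, let $\EE\subset X^s_\R$ be a closed subspace of
finite codimension, and let $T>0$. There is a low-mode control $\hat V$ of
duration less than $T$ such that $U_{\hat V}Y$ is positive and the sum of
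$U_{\hat V}\EE$ and the image of the derivative of $V\mapsto U_VY$ at $\hat V$
is dense in $X^s_\R$.
\end{proposition}

\begin{proof}
{\it Step 1. Choice of $\hat V$.} Call a low-mode control $V$ of duration $t<T$
\emph{admissible} if $U_VY$ is positive. The zero control of short duration is
admissible. Let $\mathcal N(V)$ be the finite-dimensional space of continuous
functionals $\zeta$ that vanish on $\EE$ and satisfy
$$
\zeta\big(U_V(t')^{-1}B_\psi U_V(t')Y\big)=0\quad
\text{for all }t'\in[0,t],\ \psi\in\HH.
$$
By \eqref{1.2}, it suffices to find an admissible $\hat V$ with
$\mathcal N(\hat V)=\{0\}$. Take one for which $\dim\mathcal N(\hat V)$ is
minimal, and let $\zeta\in\mathcal N(\hat V)$. Continuing a control to a longer
interval can only decrease $\mathcal N$. Therefore $\zeta\in\mathcal N(V)$ for
every admissible continuation $V$ of $\hat V$. Let $\mathcal U$ be the set of
the corresponding operators $U_V$, including $U_{\hat V}$.

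{\it Step 2. Saturation.} We claim that
\begin{equation}\label{1.4}
\zeta(U^{-1}B_\psi UY)=\zeta(U^{-1}Z_\psi UY)=0\quad
\text{for all }U\in\mathcal U,\ \psi\in\HH_j,\ j\ge0.
\end{equation}
The first expression vanishes for $j=0$. Suppose that it vanishes for some
$\psi$ and all $U\in\mathcal U$. For small $h>0$, we have
$e^{hA}U\in\mathcal U$. Since $B_\psi$ gains one derivative, the function
$h\mapsto e^{-hA}B_\psi e^{hA}UY$ is differentiable in $X^s$. Its derivative at
zero is $-Z_\psi UY$, so the second expression vanishes too.

Next, take $\varphi\in\HH$ and append to the control the short pulse of
Proposition~\ref{P:1.1}(a). The result is admissible for small $h$, because
$e^{B_\varphi}$ does not change the first component. In the limit, the second
identity holds with $Z_\psi$ replaced by
$$
e^{-B_\varphi}Z_\psi e^{B_\varphi}=Z_\psi-2B_{\varphi\psi}.
$$
Thus the first expression vanishes for $\varphi\psi$, and \eqref{1.4} follows
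by induction.

{\it Step 3. Conclusion.} Write $U_{\hat V}Y=(y,y')$. The functional
$\zeta U_{\hat V}^{-1}$ vanishes on $(0,\psi y)$ and $(\psi y,-\psi y')$ for
every trigonometric polynomial $\psi$. As $y>0$, these vectors span a dense
subspace. Hence $\zeta=0$.
\end{proof}

\subsection{Exact controllability}

We first define the set $\MM$. Let
$$
N_j=2^{b^j},\qquad P_j=N_j^{d+1},\qquad
\ZZ_j=\{n\in\Z^d:N_{j-1}<|n|\le N_j\}.
$$
For large $j$, fix an injection $\iota:\ZZ_j\to\{1,\dots,P_j\}$. For
$n\in\ZZ_j$, set
\begin{gather*}
m_n=P_j^6\iota(n),\qquad\omega_n=(1-P_j^{-4})m_n,\\
\phi_n(x)=\cos(n\cdot x)+\sin(n\cdot x),\qquad g_n=1+\phi_n,
\end{gather*}
and introduce the function
\begin{equation}\label{1.5}
\nu_j(x)=2P_j^{-\rho}\sum_{n\in\ZZ_j}\cos(m_nx_1)g_n(x).
\end{equation}
Then $|\nu_j|_r\le CP_j^{1-\rho+7r}=CP_j^{-1}$. Let $\MM$ consist of the pairs
\begin{equation}\label{1.6}
\mu_l=\mu_l^0+\sum_{j\ge j_1,\ j\equiv l\ (\mathrm{mod}\ 2)}\nu_j,\qquad l=1,2,
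\end{equation}
where $\mu_1^0,\mu_2^0$ are real trigonometric polynomials and $j_1$ is any
large integer. This set is dense in $C^r(\T^d;\R)^2$. We fix one of its
elements and write $\mu_{[j]}$ for the function $\mu_l$ with
$l\equiv j\pmod2$.

We now define the controls. Take a large integer $j_0\ge j_1$. Constants $C$
will not depend on $j_0$ or $j$. For $j\ge j_0$, let
\begin{gather*}
t_*=2^{1-j_0},\qquad t_j=t_*-2^{1-j},\qquad\chi_j(t)=\chi(2^j(t-t_j)),\\
c_j=\int\chi_j^2(t)\cos t\dd t\in[2^{-j-1},2^{-j}].
\end{gather*}
Let $\ell^1$ be the space of summable complex sequences $v=(v_n^\ep)$, where
$|n|>N_{j_0-1}$ and $\ep=\pm1$. Let $\ell^1_\R$ be the real subspace defined by
$v_n^-=\overline{v_n^+}$. For $\|v\|\le1$, the $j$-th \emph{pulse} is
\begin{equation}\label{1.7}
u_j(t)=\chi_j(t)\sum_{n\in\ZZ_j,\ \ep=\pm1}
\Big(P_j^{-\gamma}e^{-i\ep\omega_nt}
+\beta_nv_n^\ep e^{-i\ep(\omega_n+\la_n)t}\Big),
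\end{equation}
where
\begin{equation}\label{1.8}
\beta_n=\frac{P_j^{2\rho+\gamma-4}m_n^2}{2c_j}\,\la_n^{1-s}.
\end{equation}
We call the two kinds of terms in \eqref{1.7} \emph{pumps} and \emph{probes}.
Since $m_n\le P_j^7$, $N_j\le P_j^{1/2}$, and $N_{j-1}^s=P_j^{4\gamma}$, we have
for large $j$
\begin{equation}\label{1.9}
\beta_n\le P_j^{2\gamma-5}\la_n^{-s}\le P_j^{-2\gamma-5},\qquad
|\p_t^lu_j|\le C_lP_j^{1-\gamma+7l},\quad l\ge0.
\end{equation}
In particular, $\sum\|u_j\|_{C^r(\R)}<\infty$. Thus, for $v\in\ell^1_\R$, the
potential $V_v=\sum_{j\ge j_0}u_j(t)\mu_{[j]}(x)$ corresponds to a real control
of class $C^r(\R)$ supported in $[0,t_*]$. Define
$$
F(v)=e^{-t_*A}U_{V_v}(t_*)W_*,\qquad
Lv=\sum_{n,\ep}\la_n^{-s}v_n^\ep\,(i\ep\phi_n,\la_n\phi_n).
$$
Proposition~\ref{P:1.1} gives $F(v)\in X^1$. The next result, proved in
Section~\ref{S:3.3}, shows that $F(v)$ is much more regular than the
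potentials.

\begin{proposition}\label{P:1.3}
For large $j_0$, the mapping $F$ is holomorphic from the open unit ball of
$\ell^1$ to $X^s$, and
$$
\|F(v)-W_*-Lv\|_s\le C\big(P_{j_0}^{-1}+\|v\|^2\big).
$$
\end{proposition}

Applying $V_v$ and then a low-mode control $V$, we take $W_*$ to
$$
\Psi(v,V)=U_Ve^{t_*A}F(v).
$$

\begin{proposition}\label{P:1.4}
For any $T>0$, there are $j_0$, a low-mode control $\hat V$ of duration
$t<T-t_*$, and a finite-dimensional space $\mathcal V$ of low-mode controls of
duration $t$ such that $\Psi(0,\hat V)$ is positive and
$\Psi'(0,\hat V):\ell^1_\R\times\mathcal V\to X^s_\R$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $\Pi=\Pi_{N_{j_0-1}}$. The functions $\phi_n$ and $\phi_{-n}$ form an
orthonormal basis of the span of $e_n$ and $e_{-n}$ (for the normalised
measure). Hence $L$ is an isomorphism of $\ell^1_\R$ onto $(I-\Pi)X^s_\R$, with
bounds independent of $j_0$. Proposition~\ref{P:1.3} and the Cauchy inequality
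on the ball of radius $P_{j_0}^{-1/2}$ give
$\|F'(0)-L\|\le CP_{j_0}^{-1/2}$. For large $j_0$, it follows that
$$
\ell^1_\R\times\Pi X^s_\R\to X^s_\R,\qquad(v,Y')\mapsto F'(0)v+Y'
$$
is an isomorphism. Thus $F'(0)$ differs from an isomorphism by an operator of
finite rank. It is injective, and $\EE=e^{t_*A}F'(0)\ell^1_\R$ is closed and of
finite codimension.

Increasing $j_0$, we may assume that $t_*<T$ and that $Y=e^{t_*A}F(0)$ is
positive. Let $\hat V$ be given by Proposition~\ref{P:1.2} for the time
$T-t_*$. The image of $\Psi'(0,\hat V)$ is dense. It is also closed, as it
contains $U_{\hat V}\EE$. So it equals $X^s_\R$. It remains to choose
$\mathcal V$ that is mapped bijectively onto a complement of $U_{\hat V}\EE$.
\end{proof}

\section{Proof of the Main Theorem}

We need approximate controllability in the norm of $X^s$. The following
proposition is proved in Section~\ref{S:3.5}.

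\begin{proposition}\label{P:2.1}
Let $W\in X^{s+2}_\R$ be non-zero, let $Y\in X^s_\R$ be positive, and let
$\eta>0$. There is a low-mode control $V$ of duration less than $R(W)+\eta$
such that $\|U_VW-Y\|_s<\eta$.
\end{proposition}

\begin{theorem}\label{T:2.2}
Let $s$ be given by \eqref{1.3} and $\MM$ by \eqref{1.6}. Then the conclusion
of the Main Theorem holds for all non-zero $W_0,W_1\in X^{s+2}_\R$.
\end{theorem}

\begin{proof}
Take $\eta>0$ with $4\eta<T-R(W_0)-R(W_1)$. By Proposition~\ref{P:1.4} and the
inverse mapping theorem, there is an open set $\mathcal O\subset X^s_\R$ that
contains a positive state and whose points can all be reached from $W_*$ in a
time less than $\eta$.

For $W=(w,w')$, write $\check W=(w,-w')$. If a control steers $W$ to $Y$, then
the time-reversed control steers $\check Y$ to $\check W$. By
Proposition~\ref{P:2.1}, we can steer $\check W_1$ into $\check{\mathcal O}$ in
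a time less than $R(W_1)+\eta$. Reversing this control, we steer some point of
$\mathcal O$ exactly to $W_1$. Hence $W_1$ is reachable from $W_*$ in a time
less than $R(W_1)+2\eta$. The same argument applied to $\check W_0$, followed
by a time reversal, steers $W_0$ to $W_*$ in a time less than $R(W_0)+2\eta$.

Let $T'>0$ be the remaining time. Choose a smooth positive function $y$ on
$[0,T']$ equal to $\cos t$ near $0$ and to $\cos(t-T')$ near $T'$. The low-mode
control $(\ddot y+y)/y$ steers $W_*$ to itself, and we insert it between the
two parts. Each piece, extended by zero, belongs to $C^r(\R)$, so the resulting
control is of class $C^r$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For $\sigma=s+2+d$, the Cauchy--Schwarz inequality gives
$H^\sigma\times H^{\sigma-1}\subset X^{s+2}$. The result follows from
Theorem~\ref{T:2.2}.
\end{proof}

\section{Appendix}

\subsection{Estimates for the Dyson series}

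Let $u\in C_c^\infty((0,1);\mathbb C)$ and $f_1,\dots,f_\ell\in\aA^0$. Set
$\tilde B_f(t)=e^{-tA}B_fe^{tA}$ and
$$
S^\ell[f_1,\dots,f_\ell]=\int_{t_1<\dots<t_\ell}u(t_1)\cdots u(t_\ell)\,
\tilde B_{f_\ell}(t_\ell)\cdots\tilde B_{f_1}(t_1)\dd t.
$$
Here and in Section~\ref{S:3.2}, $t_1,\dots,t_\ell$ are integration variables.
Write $E_p=\ep_p\la_{k_p}$. Since
$(0,e_k)=\sum_\ep i(2\ep\la_k)^{-1}\ee_{k,\ep}$, we have
\begin{equation}\label{3.1}
S^\ell\ee_{k_0,\ep_0}=\sum\prod_{p=1}^\ell
\frac{i\hat f_p(k_p-k_{p-1})}{2E_p}
\int_{t_1<\dots<t_\ell}\prod_{p=1}^\ell u(t_p)e^{i(E_p-E_{p-1})t_p}\dd t\;
\ee_{k_\ell,\ep_\ell},
\end{equation}
where the sum is over all $(k_p,\ep_p)$, $1\le p\le\ell$. The next lemma trades
time regularity of $u$ for space regularity of the final state.

\begin{lemma}\label{L:3.1}
Let $\sigma\ge0$ be an integer, and assume that $|\p_t^lu|\le\eta\Omega^l$ for
$0\le l\le\sigma$. Then
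$$
\|S^\ell[f_1,\dots,f_\ell]W\|_\sigma\le2^\sigma\frac{\eta^\ell}{\ell!}
\big(\|W\|_\sigma+(\ell\Omega)^\sigma\|W\|_0\big)\prod_{p=1}^\ell|f_p|_0.
$$
\end{lemma}

\begin{proof}
The vector field $\p_{t_1}+\dots+\p_{t_\ell}$ is tangent to the faces of the
domain of integration. It acts on the exponential in \eqref{3.1} as
multiplication by $i(E_\ell-E_0)$. Integrating by parts $\sigma$ times, we see
that the integral multiplied by $|E_\ell-E_0|^\sigma$ is at most
$\eta^\ell(\ell\Omega)^\sigma/\ell!$ in modulus. The integral itself is at most
$\eta^\ell/\ell!$. It remains to use
$\la_{k_\ell}\le\la_{k_0}+|E_\ell-E_0|$ and $|E_p|\ge1$, and to sum.
\end{proof}

The action of the $j$-th pulse on $e^{-tA}W(t)$ is given by the operator
$$
S_j=I+\sum_{\ell\ge1}S^\ell[\mu_{[j]},\dots,\mu_{[j]}],\qquad u=u_j.
$$
By \eqref{1.9} and Lemma~\ref{L:3.1}, for every integer $\sigma\ge0$,
\begin{equation}\label{3.2}
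\|(S_j-I)W\|_\sigma\le C_\sigma P_j^{1-\gamma}
\big(\|W\|_\sigma+P_j^{7\sigma}\|W\|_0\big).
\end{equation}

\subsection{The effect of one pulse}\label{S:3.2}

We compare $S_j-I$ with the operator $G_j=\int\tilde B_{V_j(t)}(t)\dd t$, where
$$
V_j(t,x)=c_j^{-1}\chi_j^2(t)\sum_{n\in\ZZ_j,\ \ep=\pm1}
\la_n^{1-s}v_n^\ep e^{-i\ep\la_nt}g_n^2(x).
$$
Let $v^{(j)}$ be the part of $v$ indexed by $\ZZ_j$. As
$|g_n^2|_{s-1}\le C\la_n^{s-1}$, we have
\begin{equation}\label{3.3}
\|G_jW\|_s\le C\|v^{(j)}\|\,\|W\|_s.
\end{equation}

\begin{lemma}\label{L:3.2}
If $j$ is large and $\|v\|\le1$, then
$$
\|(S_j-I-G_j)\Pi_{N_j}W\|_s\le CP_j^{-1}\|W\|_s.
$$
\end{lemma}

\begin{proof}
Write $N=N_j$, $P=P_j$, $\tau=2^{-j}$, and $\mu=\mu_{[j]}$. For large $j$, any
fixed power of $\tau^{-1}$ is smaller than $N_{j-1}^{1/2}$. It suffices to take
$W=\ee_{k_0,\ep_0}$ with $|k_0|\le N$. We call a vector \emph{negligible} if
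its norm in $X^s$ is at most $CP^{-1}\la_{k_0}^s$.

{\it Step 1. Truncation.} By Lemma~\ref{L:3.1} and \eqref{1.9}, the sum of the
terms of $S_j$ with $\ell>7s$ is negligible. Write
$\mu=\mu^{<}+\nu_j+\mu^{>}$, where $\mu^{>}$ collects the terms of \eqref{1.6}
with index greater than $j$. These indices are at least $j+2$, so
$$
|\mu^{>}|_0\le CP_{j+2}^{-1}=CP^{-b^2}\le CP^{-7s-1}.
$$
By Lemma~\ref{L:3.1} and multilinearity, dropping $\mu^{>}$ produces a
negligible error. The frequencies of $\mu^{<}$ have length at most
$2P_{j-2}^7\le N_{j-1}^{1/2}$.

We expand $\mu^{<}$, and each term $P^{-\rho}e^{\pm im_nx_1}g_n$ of $\nu_j$,
into monomials $\alpha e_h$. The sum of all $|\alpha|$ is bounded. Each
frequency has the form
$$
h=(P^6h',0,\dots,0)+h'',\qquad|h''|\le N,
$$
where the \emph{carrier} $h'$ equals $0$ for $\mu^{<}$ and $\pm\iota(n)$ for
$\nu_j$. Likewise, $u_j/\chi_j$ is a sum of terms $ae^{-i\Omega t}$ with
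$$
\Omega=(P^6-P^2)z+y,\qquad z=\ep\iota(n),
$$
where $y=0$ for a pump and $y=\ep\la_n$ for a probe.

A \emph{path} of length $\ell\le7s$ is a choice, for each $p=1,\dots,\ell$, of
a monomial $\alpha_pe_{h_p}$, a term $a_pe^{-i\Omega_pt}$, and a sign $\ep_p$.
Set $k_p=k_{p-1}+h_p$ and $\xi_p=E_p-E_{p-1}-\Omega_p$. By \eqref{3.1}, the
path contributes
\begin{equation}\label{3.4}
\prod_{p=1}^\ell\frac{i\alpha_pa_p}{2E_p}\;\II\,\ee_{k_\ell,\ep_\ell},\qquad
\II=\int_{t_1<\dots<t_\ell}\prod_{p=1}^\ell\chi_j(t_p)e^{i\xi_pt_p}\dd t.
\end{equation}
Let $\Xi=\sum\xi_p=E_\ell-E_0-\sum\Omega_p$. Integration by parts as in
Lemma~\ref{L:3.1} gives
\begin{equation}\label{3.5}
|\II|\le C_M(1+\tau|\Xi|)^{-M}\quad\text{for every }M\ge0.
\end{equation}

{\it Step 2. Non-resonant paths.} Call a path \emph{non-resonant} if
$|\Xi|\ge N_{j-1}/2$. We always have $\la_{k_\ell}\le CP^7$, and $N_{j-1}$ is a
fixed positive power of $P$. Taking $M$ large in \eqref{3.5}, we see that any
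family of non-resonant paths has a negligible sum.

Let $z=\sum z_p$, and suppose that $z\ne0$. We have $E_\ell=P^6z'+O(N)$ for
some integer $z'$. Therefore
$$
\Xi=P^6(z'-z)+P^2z+O(N),\qquad P^2\le|P^2z|\le CP^3.
$$
Whether or not $z'=z$, it follows that
\begin{equation}\label{3.6}
|\Xi|\ge P^2/2\quad\text{if }z\ne0.
\end{equation}
So these paths are non-resonant. They include all paths of length one.

{\it Step 3. Paths with $z=0$.} In this case,
\begin{equation}\label{3.7}
\la_{k_\ell}\le\la_{k_0}+\sum|y_p|+|\Xi|.
\end{equation}
Together with \eqref{3.5} for $M=s$, this gives
$$
\la_{k_\ell}^s|\II|\le C\tau^{-s}\la_{k_0}^s\max_p(1+|y_p|)^s.
$$
By \eqref{1.9},
$$
\sum_{\rm pumps}|a|\le2P^{1-\gamma},\qquad
\sum_{\rm probes}|a|\le P^{-2\gamma-5},\qquad
\sum_{\rm probes}|a|(1+|y|)^s\le CP^{2\gamma-5}.
$$
Hence the paths without probes contribute at most
$C\tau^{-s}P^{1-\gamma}\la_{k_0}^s$. The paths with at least two probes, or
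with one probe and at least two pumps, contribute at most
$C\tau^{-s}P^{2\gamma-5}P^{2-2\gamma}\la_{k_0}^s$. Both sums are negligible.

There remain the paths of length two with one probe, of index $(n,\ep)$, and
one pump. As $z=0$, the pump has index $(n,-\ep)$, so
$\Xi=E_2-E_0-\ep\la_n$. Applying \eqref{3.6} to the first step alone, we get
$|\xi_1|\ge P^2/2$. Two integrations by parts in $t_1$ then give
\begin{equation}\label{3.8}
\II=\frac1{i\xi_1}\Big(\int\chi_j^2(t)e^{i\Xi t}\dd t+O(\tau P^{-1})\Big),
\qquad|\II|\le\frac{C\tau}{|\xi_1|}.
\end{equation}

{\it Step 4. Principal paths.} Call one of these remaining paths
\emph{principal} if its two carriers are $\iota(n)$ and $-\iota(n)$, in either
order, and $\ep_1$ is the sign of $\Omega_1$. Then
$E_1=\ep_1m_n+O(N)$ and $\xi_1=\ep_1P^{-4}m_n+O(N)$, so that
$$
E_1\xi_1=P^{-4}m_n^2\big(1+O(P^{-1})\big).
$$
We insert this and \eqref{3.8} into \eqref{3.4} and sum over the principal
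paths with given $n,\ep,k_2,\ep_2$. There are two orders for the carriers and
two orders for the pump and the probe. The leading term of the coefficient of
$\ee_{k_2,\ep_2}$ is therefore
$$
\frac i{2E_2}\,\frac{4P^{-2\rho-\gamma}\beta_n}{2P^{-4}m_n^2}\,v_n^\ep\,
\widehat{g_n^2}(k_2-k_0)\int\chi_j^2(t)e^{i(E_2-E_0-\ep\la_n)t}\dd t.
$$
By \eqref{1.8}, the second fraction equals $c_j^{-1}\la_n^{1-s}$. Thus the
leading terms add up exactly to $G_j\ee_{k_0,\ep_0}$. The error of each
principal path has norm at most
$CP^{-1}|v_n^\ep|\la_n^{1-s}\la_{k_2}^{s-1}$. There are boundedly many such
paths for each $n$, and $\la_{k_2}\le\la_{k_0}+2|n|$. So the total error is
negligible.

{\it Step 5. The other paths of length two.} By Step~2, we may assume that
$|\Xi|<N_{j-1}/2$. Then \eqref{3.7} gives
$\la_{k_2}\le\la_{k_0}+2\la_n\le CN$, which forces the two carriers to cancel.

If both carriers are zero, then $|k_2-k_0|\le2N_{j-1}^{1/2}$, so
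$\la_{k_2}^s\le CP^{2\gamma}\la_{k_0}^s$. By \eqref{1.9}, these paths
contribute at most $CP^{2\gamma}P^{-\gamma}P^{-2\gamma-5}\la_{k_0}^s$.

Otherwise the carriers are $\pm\iota(n')$ for some $n'\in\ZZ_j$, and either
$n'\ne n$ or $\ep_1\Omega_1<0$. In both cases $|E_1|\ge P^6/2$ and
$|\xi_1|\ge P^6/2$. There are at most $P$ values of $n'$, and
$P^{-2\rho-\gamma}\beta_n\tau\le P^{10}\la_n^{1-s}$. By \eqref{3.8}, these
paths contribute at most
$$
CP\cdot P^{-12}\cdot P^{10}\sum_{n,\ep}|v_n^\ep|\la_n^{1-s}
(\la_{k_0}+2\la_n)^{s-1}\le CP^{-1}\la_{k_0}^s.
$$
Both sums are negligible, and the lemma is proved.
\end{proof}

\subsection{Proof of Proposition~\ref{P:1.3}}\label{S:3.3}

Let $Y_{j_0-1}=W_*$ and $Y_j=S_jY_{j-1}$ for $j\ge j_0$. Then $Y_j\to F(v)$ in
$X^1$, and each $Y_j$ is a holomorphic function of $v$ with values in $X^s$.

{\it Step 1. High frequencies.} Iterating \eqref{3.2}, first with $\sigma=0$,
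we obtain $\|Y_j\|_\sigma\le C_\sigma P_j^{7\sigma}$ for every integer
$\sigma\ge0$. Since $P_{j-1}^7\le N_j^{1/2}$, it follows for $\sigma\ge s$ that
$$
\|(I-\Pi_{N_j})Y_{j-1}\|_s\le C_\sigma N_j^{s-\sigma/2}.
$$
For a large fixed $\sigma$, the right-hand side is at most $CP_j^{-7s-1}$. By
\eqref{3.2} and \eqref{3.3}, the norm of $S_j-I-G_j$ on $X^s$ is at most
$CP_j^{7s}$. Combining this with Lemma~\ref{L:3.2}, we get
\begin{equation}\label{3.9}
\|Y_j-Y_{j-1}-G_jY_{j-1}\|_s\le CP_j^{-1}(1+\|Y_{j-1}\|_s).
\end{equation}

{\it Step 2. Convergence.} The series $\sum(\|v^{(j)}\|+P_j^{-1})$ is bounded
uniformly for $\|v\|\le1$. So \eqref{3.3} and \eqref{3.9} imply that
$\|Y_j\|_s\le C$, that $Y_j$ converges in $X^s$, and that
\begin{equation}\label{3.10}
\|Y_j-W_*\|_s\le C(\|v\|+P_{j_0}^{-1}).
\end{equation}
As a bounded pointwise limit of holomorphic mappings, $F$ is holomorphic.

{\it Step 3. The linear term.} The first component of $e^{tA}W_*$ is $\cos t$.
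Hence the coefficient of $\ee_{k,\ep'}$ in $G_jW_*$ is
$$
\frac{i\ep'}{2\la_kc_j}\sum_{n,\ep}\la_n^{1-s}v_n^\ep\,\widehat{g_n^2}(k)
\int\chi_j^2(t)\cos t\;e^{i(\ep'\la_k-\ep\la_n)t}\dd t.
$$
Note that $g_n^2=2+2\phi_n+\sin(2n\cdot x)$. The terms with $k=\pm n$ and
$\ep'=\ep$ give exactly $Lv^{(j)}$. In all other non-zero terms,
$|\ep'\la_k-\ep\la_n|\ge N_{j-1}/2$, so the integral is smaller than any power
of $P_j^{-1}$. Thus
$$
\|G_jW_*-Lv^{(j)}\|_s\le CP_j^{-1}.
$$
We now sum \eqref{3.9} over $j$ and estimate $G_j(Y_{j-1}-W_*)$ by \eqref{3.3}
and \eqref{3.10}. This gives the required inequality.\qed

\subsection{Saturation property}

For $W,Y\in X^s_\R$ and $T\ge0$, write $W\rs_TY$ if, for every $\eta>0$, there
is a low-mode control $V$ of duration less than $T+\eta$ with
$\|U_VW-Y\|_s<\eta$. Propagators are continuous on $X^s$, so these relations
can be composed, with the times adding up. They are also preserved under limits
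in $Y$ and $T$. Clearly, $W\rs_Te^{TA}W$.

The technique of conjugating the free flow by large controls comes
from~\cite{DN1,P,BPP}, and part~(i) below is due to Pozzoli~\cite{P} in the
energy space. We give the proofs because we need the norm of $X^s$.

\begin{lemma}\label{L:3.3}
Let $W=(w,w')\in X^s_\R$. Let $\varphi(x)$, $a(x)>0$, and $V(t,x)$ be smooth
real functions, and let $c>0$. Then
\begin{itemize}
\item[(i)] $W\rs_0(w,w'+\varphi w)$;
\item[(ii)] $W\rs_TU_V(T)W$;
\item[(iii)] $W\rs_0(aw,w'/a)$;
\item[(iv)] if $W\in X^{s+1}$, then $W\rs_0(w,w'-a\Lambda^2(aw))$ and
$W\rs_0(w+cw',w')$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of smooth $\varphi$ for which (i) holds for all
$W$. It is stable under sums and under limits in $\aA^s$. It contains $\HH$ by
Proposition~\ref{P:1.1}(a). By \eqref{1.1},
\begin{equation}\label{3.13}
e^{-\theta B_\varphi}Ae^{\theta B_\varphi}
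=A+\theta Z_\varphi-\theta^2B_{\varphi^2},\qquad\theta\in\R.
\end{equation}
Taking $\theta=h^{-1/2}$ and using Proposition~\ref{P:1.1}(b), we find that
$e^{-\theta B_\varphi}e^{hA}e^{\theta B_\varphi}\to e^{-B_{\varphi^2}}$
strongly. So $\R\varphi\subset\mathcal C$ implies $-\varphi^2\in\mathcal C$.

Let $\mathcal K$ be the set of $k\in\Z^d$ such that
$\alpha\cos(k\cdot x+\vartheta)\in\mathcal C$ for all real $\alpha,\vartheta$.
It contains zero and the coordinate vectors. For $k,l\in\mathcal K$, the sum of
the squares of
$$
\alpha\cos(k\cdot x+\vartheta)+\cos(l\cdot x)\quad\text{and}\quad
\alpha\sin(k\cdot x+\vartheta)+\sin(l\cdot x)
$$
equals $\alpha^2+1+2\alpha\cos((k-l)\cdot x+\vartheta)$. Hence
$k-l\in\mathcal K$. Thus $\mathcal K=\Z^d$, which proves~(i).

Part (ii) follows from (i) and Proposition~\ref{P:1.1}(c). For (iii), take
$\varphi=\log a$. By \eqref{3.13},
$$
e^{-B_\varphi/h}\,e^{h(A+h^{-2}B_{\varphi^2})}\,e^{B_\varphi/h}
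=e^{hA+Z_\varphi},
$$
and it remains to use (i), (ii), and Proposition~\ref{P:1.1}(b).

For (iv), let $\mathsf C=\cos(h\Lambda)$ and
$\mathsf S=\Lambda^{-1}\sin(h\Lambda)$. Conjugating $e^{hA}$ by the operator in
(iii), we get
$$
W\rs_h\big(a^{-1}\mathsf C(aw)+a^{-1}\mathsf S(w'/a),\
a\mathsf C(w'/a)-a\Lambda^2\mathsf S(aw)\big).
$$
Both $\mathsf C$ and $h^{-1}\mathsf S$ tend strongly to the identity on each
$\aA^\sigma$. Replacing $a$ by $h^{-1/2}a$, or by the constant $(h/c)^{1/2}$,
and letting $h\to0^+$, we obtain the two assertions.
\end{proof}

\subsection{Proof of Proposition~\ref{P:2.1}}\label{S:3.5}

Fix $T>R(W)$. It suffices to show that $W\rs_TY$.

{\it Step 1. Every point can be influenced.} Let $w$ be the free solution
issued from $W$, and let $x_0\in\T^d$. For a smooth potential $V$, let $\xi_V$
be the solution of
$$
\p_t^2\xi+\Lambda^2\xi=Vw
$$
with zero initial data. We claim that $\xi_V(T,x_0)\ne0$ for some $V$.

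Suppose the contrary. By approximation, $\xi_V(T,x_0)=0$ also for $V=f/w$,
where $f$ is any test function supported in the open set
$\{0<t<T,\ w\ne0\}$. Lifting to $\R^d$, we see that, for $0<t<T$, the function
$w$ vanishes on the support of
$$
\sum_{l\in2\pi\Z^d}\Gamma(T-t,x-x_0-l).
$$
Here $\Gamma$ is the forward fundamental solution of $\p_t^2+\Lambda^2$ on
$\R^{1+d}$. Its singular support is the cone $|x|=t$, and the sum is locally
finite. A dense set of points of the cone $|x-x_0|=T-t$ lies on none of its
other translates, and the sum is singular at those points. Hence $w$ vanishes
on this cone. In other words, $\tilde w(x)=w(T-|x-x_0|,x)$ is zero for
$|x-x_0|<T$. The energy identity in the solid cone reads
$$
\int_{|x-x_0|<T}\big((\p_tw)^2+|\nabla w|^2+w^2\big)\big|_{t=0}\dd x
=\int_{|x-x_0|<T}\big(|\nabla\tilde w|^2+\tilde w^2\big)\dd x.
$$
So $W$ vanishes on a ball of radius $T>R(W)$, which is a contradiction.

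{\it Step 2. Making the zero set regular.} By compactness, there are smooth
potentials $V^1,\dots,V^p$ such that the functions $\xi_{V^l}(T,\cdot)$ have no
common zero. For $\theta\in\R^p$, let $w_\theta$ be the first component of
$U_{\sum\theta_lV^l}(T)W$. The function $(\theta,x)\mapsto w_\theta(x)$ is of
class $C^s$, with $s>d$. Its gradient in $\theta$ at $\theta=0$ is
$(\xi_{V^l}(T,x))_l$, so this gradient vanishes nowhere for small $\theta$. By
the parametric transversality theorem, zero is a regular value of $w_\theta$
for almost every small $\theta$. Thus Lemma~\ref{L:3.3}(ii) gives
$W\rs_T(w_1,w_1')\in X^{s+2}_\R$, where $\nabla w_1\ne0$ on the compact set
$\{w_1=0\}$.

{\it Step 3. Reaching a positive state.} On $\{w_1=0\}$, we have
$$
w_1'-a\Lambda^2(aw_1)=w_1'+a^2\Delta w_1+2a\nabla a\cdot\nabla w_1.
$$
For $a=e^{Mw_1}$, the right-hand side equals
$w_1'+\Delta w_1+2M|\nabla w_1|^2$, which is positive if $M$ is large. It stays
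positive for a smooth $a>0$ close to $e^{Mw_1}$ in $C^1$. By
Lemma~\ref{L:3.3}(iv), $W\rs_T(w_1,w_2')\in X^{s+1}_\R$ with $w_2'>0$ on
$\{w_1=0\}$.

For large $M'$, the function $w_2'+M'w_1^2$ is positive everywhere. Applying
Lemma~\ref{L:3.3}(i) with a smooth $\varphi$ uniformly close to $M'w_1$, we get
$W\rs_T(w_1,w_3')\in X^{s+1}_\R$ with $w_3'>0$. The second assertion of
Lemma~\ref{L:3.3}(iv), with $c$ large, now gives $W\rs_T(w_4,w_3')\in X^s_\R$
with $w_4=w_1+cw_3'>0$.

{\it Step 4. Conclusion.} Write $Y=(y,y')$. By density, parts (iii) and (i) of
Lemma~\ref{L:3.3} remain true for positive $a\in\aA^s$ and real
$\varphi\in\aA^{s-1}$. We apply them successively with $a=y/w_4$ and
$\varphi=(y'-w_3'/a)/y$, and obtain $W\rs_TY$.\qed

\begin{thebibliography}{99}
\bibitem{AS} A.~Agrachev and A.~Sarychev. Navier--Stokes equations:
controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.},
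7:108--152, 2005.
\bibitem{BMS} J.~M.~Ball, J.~E.~Marsden, and M.~Slemrod. Controllability for
distributed bilinear systems. \emph{SIAM J. Control Optim.}, 20:575--597, 1982.
\bibitem{B} K.~Beauchard. Local controllability and non-controllability for a
1D wave equation with bilinear control. \emph{J. Differential Equations},
250:2064--2098, 2011.
\bibitem{BL} K.~Beauchard and C.~Laurent. Local controllability of 1D linear
and nonlinear Schr\"odinger equations with bilinear control. \emph{J. Math.
Pures Appl.}, 94:520--554, 2010.
\bibitem{BPP} K.~Beauchard, T.~Perrin, and E.~Pozzoli. Approximate
controllability of a bilinear wave equation and minimum time.
arXiv:2601.19544, 2026.
\bibitem{CMU} P.~Cannarsa, P.~Martinez, and C.~Urbani. Bilinear control of a
degenerate hyperbolic equation. \emph{SIAM J. Math. Anal.}, 55, 2023.
\bibitem{C} J.-M.~Coron. \emph{Control and Nonlinearity}. American Mathematical
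Society, 2007.
\bibitem{DN1} A.~Duca and V.~Nersesyan. Bilinear control and growth of Sobolev
norms for the nonlinear Schr\"odinger equation. arXiv:2101.12103, 2021.
\bibitem{DN} A.~Duca and V.~Nersesyan. Local exact controllability of the 1D
nonlinear Schr\"odinger equation in the case of Dirichlet boundary conditions.
arXiv preprint, 2022.
\bibitem{K} A.~J.~Krener. A generalization of Chow's theorem and the bang-bang
theorem to nonlinear control problems. \emph{SIAM J. Control}, 12:43--52, 1974.
\bibitem{LR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la
chaleur. \emph{Comm. Partial Differential Equations}, 20:335--356, 1995.
\bibitem{N} V.~Nersesyan. Small-time global exact controllability of nonlinear
Schr\"odinger equations on the circle with bilinear controls.
arXiv:2611.29575, 2026.
\bibitem{P} E.~Pozzoli. Small-time global approximate controllability of
bilinear wave equations. \emph{J. Differential Equations}, 388:421--438, 2024.
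\end{thebibliography}
\end{document}
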